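\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{{\underline{u}}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Nb}{\underline{N}}
\newcommand{\Db}{\underline{D}}
\newcommand{\Qb}{\underline{Q}}
\newcommand{\Pb}{\underline{P}}
\newcommand{\Rb}{\underline{R}}
\newcommand{\Eb}{\underline{E}}
\newcommand{\Gb}{\underline{G}}
\newcommand{\ab}{\underline{a}}
\newcommand{\eb}{\underline{e}}
\newcommand{\mb}{\underline{m}}
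\newcommand{\zb}{\underline{z}}
\newcommand{\mub}{\underline{\mu}}
\newcommand{\xib}{\underline{\xi}}
\newcommand{\betab}{\underline{\beta}}
\newcommand{\lamb}{\underline{\lambda}}
\newcommand{\Thb}{\underline{\Theta}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\grad}{grad}

\title{Large Data of Bounded Variation across a Foliation\\ for the 3D Irrotational Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove well-posedness, two-sided lifespan bounds, and a continuation criterion for the $3D$ irrotational and isentropic compressible Euler equations, for large data that are smooth along the leaves of a foliation and only of bounded variation across them. Away from vacuum, Oleinik's one-sided condition gives local existence, and uniqueness among all entropy solutions. The data may jump across a dense set of leaves, and the jumps may vanish on arbitrary closed sets. For smooth data with large compression, the lifespan is comparable to the reciprocal of the compression, as in Lax's $1D$ theory. Both results follow from estimates in double-null coordinates that stay uniform when either or both of the sound foliations degenerate. In the region that we study, the collapse of a foliation is the only way in which the solution can break down. We assume no symmetry, no smallness, and no compatibility conditions.

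\medskip
\noindent\textbf{Keywords:} double-null foliation; bounded variation; rarefaction waves; shock formation; continuation criteria; paradifferential calculus

\medskip
\noindent\textbf{Mathematics Subject Classification:} 35Q31; Secondary: 35L67, 35L72, 76N10.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns $3D$ irrotational and isentropic compressible flows whose initial data are smooth along the leaves of a foliation, but have merely \emph{bounded variation} across the leaves. Such data launch two families of large, rough sound waves that pass through each other. We track both families with a double-null foliation. Speck and Yu \cite{SY} recently constructed these foliations for $C^\infty$ solutions, in regions whose size depends on many transversal derivatives of the fluid. Here the size of the region depends on the transversal behavior of the data only through their total variation, unless a foliation collapses.

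\begin{theorem}[Main results, informal version]
Consider such data, away from vacuum. For a length of time fixed by their variation and their smoothness along the leaves, the $3D$ flow obeys the following laws of the $1D$ theory.
\begin{enumerate}
\item A smooth solution continues until one of the two sound foliations collapses. Up to that moment, the fluid variables and their derivatives along the intersections of the two foliations remain bounded.
\item If the initial compression $\kappa$ is large, then the lifespan is comparable to $1/\kappa$.
\item If $\kappa<\infty$, then there is a unique entropy solution for a time comparable to $1/(1+\kappa)$, even when the data are discontinuous. It is Lipschitz at positive times.
\end{enumerate}
\end{theorem}

The precise statements are Theorems~\ref{T:geo}, \ref{T:life}, and \ref{T:BV}, respectively. The following features are, to our knowledge, new for a multi-dimensional gas.

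\begin{itemize}
\item The data need not be piecewise smooth. They can have infinitely many jumps and a singular continuous part, in both acoustic families at once and with large amplitude.
\item The strength of a rarefaction wave need not be bounded from below. A fan can close up along an arbitrary closed subset of its initial surface.
\item Shock formation is proved with no control of second transversal derivatives, no convexity condition, and no assumption that one family dominates.
\item The opening of a fan and the formation of a shock are handled by a single energy estimate.
\end{itemize}

\begin{remark}[What is not covered]
Unlike \cite{SY}, we do not allow vorticity or entropy, and we pose the data at $t=0$. Our proof relies on there being exactly two characteristic families. We work on $\R\times\T^2$, and we do not continue solutions past the formation of a shock.
\end{remark}

\subsection{The Equations and the Initial Data}

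Let $\Sigma:=\R\times\T^2$, with coordinates $x\in\R$ and $y=(y^1,y^2)\in\T^2$. The unknown $U=(\rho,v)$ solves
\begin{equation}\label{E:euler}
\p_t\rho+\dive(\rho v)=0,\qquad \p_t(\rho v)+\dive(\rho v\otimes v)+\grad p(\rho)=0 .
\end{equation}
We assume that $p$ is smooth on $(0,\infty)$, with $p'>0$ and $p''\ge0$. This includes all polytropic and isothermal gases. The sound speed is $c:=\sqrt{p'}$, and $\sigma(\rho)$ denotes a primitive of $c/\rho$. By an \emph{entropy solution} we mean a weak solution with $\rho$, $1/\rho$, $v$ bounded that satisfies the local energy inequality, with its initial data, in the sense of distributions.

Fix a smooth function $f(r,y)$ with $\p_rf>0$ and with $f=r$ for large $|r|$. The leaves $\{x=f(r,y)\}$ foliate $\Sigma$. Let $\nu(r,y)$ be their unit normal, pointing toward increasing $r$. We regard the data $U_0=(\rho_0,v_0)$ as functions of $(r,y)$, and we define their Riemann invariants by
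\[
\RR_\pm:=v_0\cdot\nu\pm\sigma(\rho_0).
\]

\begin{definition}[Admissible data and their compression]\label{D:data}
Let $M=(M_k)_{k\ge0}$ be a sequence of numbers larger than $1$. We call $U_0$ \emph{$M$-admissible} if the following hold.
\begin{enumerate}
\item[(D1)] For every $k$, the map $r\mapsto U_0(r,\cdot)\in C^k(\T^2)$ has supremum and total variation at most $M_k$.
\item[(D2)] $\curl v_0=0$ in distributions, and $U_0$ is constant on each of the two ends of $\Sigma$.
\item[(D3)] $\frac12\big(\RR_+(r_1,y)-\RR_-(r_2,y)\big)\in\sigma([M_0^{-1},M_0])$ whenever $0\le r_2-r_1\le M_0^{-1}$.
\end{enumerate}
The \emph{compression} $\kappa\in[0,\infty]$ of $U_0$ is the smallest number such that both functions $r\mapsto\RR_\pm(r,y)+\kappa r$ are nondecreasing for every $y$.
\end{definition}

Condition (D3) is the usual one that keeps the interaction of nearby waves from creating a vacuum. The condition $\kappa<\infty$ is Oleinik's.

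As an example, take $f=r$, $\rho_0=1$, and
\[
v_0=\grad\Big(\chi(x)\sum_n b_n(y)\,(x-x_n)_+\Big),
\]
where $\chi\in C_c^\infty$ equals $1$ on $[-1,2]$ and the $x_n$ are dense in $[0,1]$. Suppose that the $b_n\ge0$ are summable in every $C^k$, and that $\sum\sup b_n$ is small enough for (D3). These data are admissible for some $M$ and have $\kappa<\infty$. The zero set of each $b_n$ can be any closed set.

\subsection{Further Context}

\subsubsection{Previous work on double-null foliations}
Rendall \cite{Re} solved the smooth characteristic initial value problem for wave equations, and Luk \cite{Luk} enlarged the existence region for Einstein's equations. Speck and Yu \cite{SY} proved the corresponding theorem for $3D$ Euler flow. Their continuation criterion assumes bounds on all derivatives of the fluid. In general relativity, the passage from smooth data to data that are rough across the two foliations is due to Luk and Rodnianski \cite{LR1,LR2}, whose work is a model for ours. Their metrics are continuous and their foliations do not degenerate. For a gas, the acoustical metric jumps with the fluid, and genuine nonlinearity makes the foliations degenerate.

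\subsubsection{Previous work on rough data}
In one dimension, the one-sided condition goes back to Oleinik \cite{Ol57}, the lifespan law to Lax \cite{Lax}, and the BV theory to Glimm \cite{Gl}. In several dimensions, Rauch \cite{Ra} showed that isotropic BV estimates fail. In isotropic Sobolev spaces, $3D$ irrotational flow is well-posed in $H^s$ for $s>2$ \cite{ST}. Data with a jump do not lie even in $H^{1/2}_{\rm loc}$.

Piecewise smooth solutions were constructed by Majda \cite{Ma} for shocks, by M\'etivier \cite{Me91} for sonic waves, and by Alinhac \cite{Al89} for rarefaction waves, under compatibility conditions. The closest result to Theorem~\ref{T:BV} is that of Luo and Yu \cite{LY1,LY2}. They treat, without compatibility conditions, small irrotational $2D$ perturbations of a planar Riemann problem with two rarefaction waves. The perturbation is smooth on each side of one jump and is small compared to the strengths of both waves. See also \cite{JL1,JL2} for mixed wave patterns and for vacuum states. Solutions that are rough across a whole foliation were studied by Rauch and Reed \cite{RR} for semilinear two-speed equations, and by Corli and Gu\`es \cite{CG} for linearly degenerate fields in one dimension.

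\subsubsection{Connections to shock formation}
Multi-dimensional shock formation was established by Alinhac \cite{Al99} and Christodoulou \cite{Ch07}, and was developed further in, for example, \cite{CM,LS,BSV,SV,AS22,AS26}. Several of these works allow vorticity and entropy, and they describe the singularity in far more detail than we do. They concern regimes in which one acoustic family dominates, and their estimates involve higher transversal derivatives of the data.

\subsection{Main Theorems and Ideas of the Proof}

Throughout, the equation of state and the foliation are fixed, and all constants may depend on them. We write $\boldsymbol\p$ for the Cartesian spacetime gradient.

\begin{theorem}[Well-posedness]\label{T:BV}
There is $C=C(M)$ with the following property. Let $U_0$ be $M$-admissible with $\kappa<\infty$, and let $T:=1/(C(1+\kappa))$. Then \eqref{E:euler} has an irrotational entropy solution $U$ on $[0,T]\times\Sigma$ with data $U_0$. It satisfies the local energy equality and is locally Lipschitz for $t>0$. For every $x_0\in\R$, the following hold almost everywhere:
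\begin{equation}\label{E:BVbounds}
|\boldsymbol\p U|\le \frac Ct,\qquad (\p_iv_j)\ge-C(1+\kappa)\,\mathrm{Id},\qquad \int_{|x-x_0|\le1}|\boldsymbol\p U(t)|\,dx\,dy\le C(1+\kappa).
\end{equation}
If $\tilde U$ is any entropy solution, irrotational or not, with data $\tilde U_0$, then for all $b>0$ and almost all $t\le T$,
\begin{equation}\label{E:stab}
\|\tilde U(t)-U(t)\|_{L^2(|x|\le b)}\le C'\|\tilde U_0-U_0\|_{L^2(|x|\le b+C't)},
\end{equation}
where $C'$ depends only on $M$ and on the bounds for $\tilde\rho,1/\tilde\rho,\tilde v$. In particular, $U$ is the only entropy solution with data $U_0$.
\end{theorem}

\begin{theorem}[Lifespan]\label{T:life}
There is $C=C(M)$ such that, for smooth $M$-admissible data, the lifespan $T_*$ of the smooth solution satisfies
\[
T_*\ge\frac1{C(1+\kappa)},\qquad\text{and}\qquad T_*\le\frac C\kappa\quad\text{if }\kappa\ge C .
\]
\end{theorem}

\subsubsection{Geometric unknowns}
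We use coordinates $(u,\ub,y)$, where $u$ and $\ub$ are eikonal functions that start from the given foliation. As in \cite{Ch19}, we treat the Cartesian coordinates $t,x$ as unknowns. The leaves are labeled by the variation of the data. Thus one derivative in $u$ and one in $\ub$ are bounded, but the inverse foliation densities $\mu=\p_ut$ and $\mub=\p_\ub t$ have no positive lower bound. The two constraints on the proof are that we may not divide by $\mu$ or $\mub$, and that we may not differentiate twice in $u$ or twice in $\ub$.

\subsubsection{A model problem}
In terms of Alinhac's good unknown \cite{Al86,Al89}, the linearized equation resembles
\[
\p_u\p_\ub\psi=\mu\mub\,\Delta_y\psi .
\]
This equation is only weakly hyperbolic, and its coefficient is rough in $u$ and $\ub$. At tangential frequency $\Lambda$ we put $\eps=\Lambda^{-2}$ and use the multiplier $(\mu+\eps)^{-1}\p_u+(\mub+\eps)^{-1}\p_\ub$. The resulting identity contains $\p_\ub\mu$ and $\p_u\mub$, which are controlled, but neither $\p_u\mu$ nor $\p_\ub\mub$. Regularizations of this kind, combined with Glaeser's inequality \cite{Gla}, are classical for weakly hyperbolic equations; compare \cite{Ol70,CJS}. Rarefaction contributes a term of the good sign. Compression is absorbed by a weight built from the time that remains along each family of rays. The weight costs a fixed number of tangential derivatives.

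\subsubsection{Closing the estimates}
A fixed loss is harmless, because the remainder in Bony's paralinearization \cite{Bo} is twice as smooth as the solution. Hence a bound for $k$ tangential derivatives implies a bound for $2k-J$ of them, with $J$ independent of $k$. In the other direction, in a thin region the $1D$ Riemann invariants bound $k$ derivatives by the data, provided that $k+6$ derivatives are bounded by any constant at all. Together, these two facts close a bootstrap argument.

\subsection{Paper Outline}
\begin{itemize}
\item Section~\ref{S:notation} fixes notation, and Section~\ref{S:geometry} sets up the acoustic geometry.
\item Section~\ref{S:linear} derives the linearized equations.
\item Section~\ref{S:pointwise} contains the pointwise estimates along the rays.
\item Sections~\ref{S:thin} and \ref{S:energy} prove the two halves of the bootstrap argument.
\item Section~\ref{S:main} proves the continuation criterion and deduces Theorems~\ref{T:BV} and \ref{T:life}.
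\end{itemize}

\section{Notation and the Wave Formulation of the Equations}\label{S:notation}

Greek indices refer to $(t,x,y^1,y^2)$ and capital Latin indices to $y$. Repeated indices are summed, and a dot between a covector and a vector denotes their pairing. The symbol $\nabla$ always means the gradient in $y$ alone. We write $b_\pm:=\max(\pm b,0)$ for a scalar $b$. We often use Glaeser's inequality,
\begin{equation}\label{E:glaeser}
|\nabla F|^2\le2\|\nabla^2F\|_{L^\infty}\,F\qquad\text{if }F\ge0\text{ on }\T^2,
\end{equation}
which follows from Taylor's formula.

Let $\mathfrak h(\rho)$ be a primitive of $c^2/\rho$, let $B:=(1,v)$, and define the covector
\[
\Psi:=\big(-\tfrac12|v|^2-\mathfrak h(\rho),\,v\big).
\]
It determines $(\rho,v)$, and $\p\rho/\p\Psi_\alpha=-\rho c^{-2}B^\alpha$. For smooth irrotational flows, \eqref{E:euler} is equivalent to the closedness of $\Psi$ together with the conservation of mass:
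\begin{equation}\label{E:wave}
\p_\alpha\Psi_\beta=\p_\beta\Psi_\alpha,\qquad \p_\alpha(\rho B^\alpha)=g^{\alpha\beta}\p_\alpha\Psi_\beta=0 .
\end{equation}
Here $g^{\alpha\beta}:=\p(\rho B^\alpha)/\p\Psi_\beta$ is conformal to the inverse acoustical metric. For a covector $n$ with spatial part $n_\Sigma$,
\begin{equation}\label{E:metric}
g^{-1}(n,n)=\rho c^{-2}\big(-(B\cdot n)^2+c^2|n_\Sigma|^2\big).
\end{equation}
Locally, \eqref{E:wave} is a scalar quasilinear wave equation for a potential of $\Psi$. Until Section~\ref{SS:BVproof}, the data are smooth and $M$-admissible.

\section{Acoustic Geometry}\label{S:geometry}

\subsection{The Null Frame}
Consider a torus $X(y)=(t(y),x(y),y)$ carrying a state $\Psi$. Put $X_A:=\p_AX$ and $\pp:=(\Psi,\nabla t,\nabla x)$. The covectors with $x$-component $1$ that annihilate $X_1$ and $X_2$ are $n(\lambda)=(-\lambda,1,\lambda\nabla t-\nabla x)$. When $\nabla t=0$, they are null exactly for the two simple roots
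\[
v\cdot(1,-\nabla x)\pm c\sqrt{1+|\nabla x|^2}.
\]
For small $\nabla t$ these roots persist as smooth functions $\lambda>\lamb$ of $\pp$. We define
\begin{gather*}
\ell:=\lambda-\lamb,\qquad e:=(1,\lambda,0,0),\qquad \eb:=(1,\lamb,0,0),\qquad N:=-\frac{n(\lambda)}\ell,\qquad \Nb:=\frac{n(\lamb)}\ell,\\
\Omega:=-g^{-1}(N,\Nb),\qquad L:=-\Omega^{-1}g^{-1}N,\qquad \Lb:=-\Omega^{-1}g^{-1}\Nb .
\end{gather*}
Then $N$ annihilates $e$, $L$, $X_A$, and takes the value $1$ on $\eb$ and $\Lb$. The same holds with underlined and non-underlined quantities exchanged. Hence
\begin{equation}\label{E:frame}
L=e+\beta^AX_A,\qquad\Lb=\eb+\betab^AX_A,\qquad g^{-1}=\Omega\big(-L\otimes\Lb-\Lb\otimes L+2h^{AB}X_A\otimes X_B\big),
\end{equation}
where $\beta,\betab,h$ are smooth functions of $\pp$. At $\nabla t=0$ we have $B\cdot N=B\cdot\Nb=\frac12$ and $\Omega>0$, and $h$ is positive definite.

Let $\PP_0$ be the compact set of those $\pp$ for which
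\[
M_0^{-1}\le\rho\le M_0,\qquad |v|\le2M_0+\sigma(M_0)-\sigma(M_0^{-1}),\qquad\nabla t=0,\qquad|\nabla x|\le\sup|\nabla f| .
\]
We fix a compact neighborhood $\PP$ of $\PP_0$ that is the product of a set of states and two balls. We take it so small that on $\PP$ the frame is defined, the quantities $B\cdot N$, $B\cdot\Nb$, $\Omega$, $h$ are positive, and
\begin{equation}\label{E:tilt}
\sup_\PP\big(|\beta|+|\betab|\big)\cdot\sup_\PP|\nabla t|\le\tfrac14 .
\end{equation}

Since $B\cdot N=c|N_\Sigma|$, the derivatives of $v$ and $\sigma$ with respect to $\Psi$ in the direction $N$ are
\begin{equation}\label{E:polar}
N_\gamma\frac{\p v}{\p\Psi_\gamma}=N_\Sigma,\qquad N_\gamma\frac{\p\sigma}{\p\Psi_\gamma}=-|N_\Sigma| .
\end{equation}
By \eqref{E:metric}, the coefficient of genuine nonlinearity is therefore
\begin{equation}\label{E:G}
G:=-\frac1{2\Omega}\frac{\p g^{\alpha\beta}}{\p\Psi_\gamma}N_\alpha N_\beta N_\gamma=\frac{\rho\,(c+\rho c')}{\Omega c^2}\,|N_\Sigma|^3>0 .
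\end{equation}
The same formulas hold for $\Nb$, and they define $\Gb>0$.

\subsection{Geometric Solutions}

\begin{definition}
A \emph{geometric solution} is a smooth function $V=(t,x,\Psi)$ of $(u,\ub,y)$ with $\pp\in\PP$ that has the following two properties. First, the map $X=(t,x,y)$ satisfies
\begin{equation}\label{E:X}
\p_uX=\mu\eb,\qquad\p_\ub X=\mub e,\qquad\text{where }\mu:=\p_ut>0,\quad\mub:=\p_\ub t>0 .
\end{equation}
Second, $\Psi\circ X^{-1}$ solves \eqref{E:wave} locally.
\end{definition}

The second property makes sense because $\det dX=\ell\mu\mub>0$. We have $N=\mu\,du$ and $\Nb=\mub\,d\ub$, so $u$ and $\ub$ are eikonal functions. The generators of their level sets are
\[
D:=\p_\ub+\mub\beta^A\p_A,\qquad\Db:=\p_u+\mu\betab^A\p_A,\qquad\text{so that}\quad DX=\mub L,\quad\Db X=\mu\Lb .
\]
Each statement below has a \emph{conjugate}, obtained by exchanging underlined and non-underlined quantities. We prove one of the two and use both.

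The tensor $H_{\alpha\beta}:=\p_\alpha\Psi_\beta$ is symmetric and $g$-trace free. We split it as
\begin{equation}\label{E:H}
H=H^\flat+Q\,N\otimes N+\Qb\,\Nb\otimes\Nb,\qquad Q:=H(\Lb,\Lb),\quad\Qb:=H(L,L).
\end{equation}
Then $H^\flat$ is symmetric and trace free, and
\[
H^\flat X_A=\p_A\Psi,\qquad H^\flat(L,L)=H^\flat(\Lb,\Lb)=0,\qquad H^\flat(L,\Lb)=h^{AB}X_A\cdot\p_B\Psi .
\]
So $H^\flat$ is a smooth function of $(\pp,\nabla\Psi)$. With $a:=\mu Q$ and $\ab:=\mub\Qb$, we get
\begin{equation}\label{E:a}
\p_u\Psi=\mu H^\flat\eb+aN,\qquad\p_\ub\Psi=\mub H^\flat e+\ab\Nb .
\end{equation}
In particular, $a=(\p_u\Psi-\mu H^\flat\eb)\cdot\eb$ can be expressed without dividing by $\mu$.

\subsection{Labels, Regions, and Norms}\label{SS:labels}
Fix a large integer $k_0$. By (D1), there is a smooth function $\vartheta(r)$, equal to $1$ for large $|r|$, such that
\[
\vartheta\ge1+\sum_{k\le k_0}2^{-k-1}M_k^{-1}\|\p_rU_0(r,\cdot)\|_{C^k},\qquad\int_\R(\vartheta-1)\,dr\le2 .
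\]
Define a new label $s$ by $ds=\vartheta\,dr$, and write $r=r(s)$. The initial condition for $V$ is
\begin{equation}\label{E:ic}
V(-s,s,y)=\big(0,\ f(r(s),y),\ \Psi_0(r(s),y)\big),
\end{equation}
where $\Psi_0$ denotes the covector that corresponds to $U_0$. From now on, all geometric solutions satisfy \eqref{E:ic}.

The \emph{width} of a point $(u,\ub)$ is $r(\ub)-r(-u)$. The \emph{strip} $\St_\eta$ is the set of points whose width lies in $[0,\eta]$. The \emph{triangle} with apex $(u_1,\ub_1)$ is
\[
\{u\le u_1,\ \ub\le\ub_1,\ u+\ub\ge0\},
\]
and its width is that of its apex. Its \emph{base} is the side on which $u+\ub=0$. All widths will be at most $1$, so that $u_1+\ub_1\le3$. We omit the factor $\T^2$ from the names of regions.

On a triangle or a strip we set
\[
\|V\|_k:=\sup_{(u,\ub)}\Big(\|V\|_{C^k(\T^2)}+\|\p_uV\|_{C^k(\T^2)}+\|\p_\ub V\|_{C^k(\T^2)}\Big).
\]
The equations involve $x$ only through its derivatives, and in the first term we replace $x$ by $x-r(\ub)$.

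Let $\DD_k$ be the same supremum taken over $\{u+\ub=0\}$, with $\|(a,\ab)\|_{C^k}$ added. Differentiating \eqref{E:ic} in $s$ gives
\[
\mu=\mub=\ell^{-1}\p_sf,\qquad \ab\Nb-aN=\p_s\Psi_0-\mu H^\flat(e-\eb)\qquad\text{on }\{u+\ub=0\}.
\]
Hence $\DD_k$ is finite for every $k$, and
\begin{equation}\label{E:Dk}
\DD_k\le C(M,k)\qquad\text{for }k\le k_0,
\end{equation}
with a constant that does not depend on $k_0$.

\section{The Linearized Equations}\label{S:linear}

\subsection{Coefficients and Variations}
A \emph{coefficient} is a smooth function of $\pp$ and of finitely many of the quantities $\nabla^{j+1}V$, $\nabla^j\p_uV$, $\nabla^j\p_\ub V$, $\nabla^j\p_u\p_\ub V$, $j\ge0$. We denote coefficients by $\fc$. Thus $\mu$, $a$, and $H^\flat$ are coefficients, whereas $1/\mu$, $Q$, and $\p_u\mu$ are not. We write $\fb$ for any coefficient that is \emph{linear} in $(\p_\ub V,\nabla\p_\ub V)$ and otherwise depends only on $\nabla^{\le2}V$.

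Let $\dot V=(\dot t,\dot x,\dot\Psi)$ be an arbitrary smooth function, and put $\dot X:=(\dot t,\dot x,0,0)$. For a coefficient $\Phi$, given by a formula in terms of $V$, let $\dot\Phi$ be the linearization of that formula in the direction $\dot V$. We write $\dot g$ for the linearization of $g^{-1}$. The symbol $\doteq$ means equality, for every $\dot V$, up to a fixed finite sum of terms $\fc\,\dot\Phi$ in which the coefficient $\Phi$ vanishes on the solution. So any true relation between coefficients may be linearized, at the price of replacing $=$ by $\doteq$.

We introduce the following linear forms in $\dot V$, where $i$ ranges over $u,\ub,y^1,y^2$:
\begin{equation}\label{E:unknowns}
\begin{gathered}
\xi:=N\cdot\dot X,\qquad\zeta:=\dot\Psi-H^\flat\dot X,\qquad z:=\Lb\cdot\zeta,\qquad\psi_i:=\dot\Psi\cdot\p_iX-\dot X\cdot\p_i\Psi,\\
q_A:=\psi_A=X_A\cdot\zeta,\qquad P:=\psi(D),\qquad\Pb:=\psi(\Db).
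\end{gathered}
\end{equation}
The conjugates of $\xi$ and $z$ are $\xib=\Nb\cdot\dot X$ and $\zb=L\cdot\zeta$. The one-form $\psi$ is the good unknown. Since $\dot X=\xi\eb+\xib e$, and since $(L,\Lb,X_1,X_2)$ is a frame, we have
\begin{equation}\label{E:recover}
\dot V=\fc\cdot(\xi,\xib,z,\zb,q).
\end{equation}

\subsection{The Transport Part}

\begin{lemma}\label{L:transport}
We have
\begin{align}
D\xi&\doteq(DN)\cdot\dot X-\frac{\mub}{2\Omega}\,\dot g(N,N),\label{E:xi}\\
Dz&\doteq\mub h^{AB}\p_Aq_B+\fb\cdot\dot V .\label{E:z}
\end{align}
\end{lemma}

\begin{proof}
In this proof $i$ ranges over $\ub,y^1,y^2$. Linearizing $N\cdot\p_iX=0$ gives $N\cdot D\dot X\doteq-\mub L\cdot\dot N$. Linearizing $g^{-1}(N,N)=0$ gives $2\Omega L\cdot\dot N\doteq\dot g(N,N)$. These two identities prove \eqref{E:xi}.

For \eqref{E:z}, define the vectors
\[
Y^\ub:=-2\Omega\Lb=2g^{-1}\Nb,\qquad Y^A:=2\Omega\mub\big(h^{AB}X_B-\beta^A\Lb\big).
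\]
By \eqref{E:frame}, the symmetric part of $Y^i\otimes\p_iX$ is $\mub g^{-1}$. Contracting with $H$ gives the characteristic constraint $Y^i\cdot\p_i\Psi=0$. We linearize the constraint and use \eqref{E:a}:
\[
Y^i\cdot\p_i\dot\Psi+H^\flat(\dot Y^i,\p_iX)+\ab\,\Nb\cdot\dot Y^\ub\doteq0 .
\]
Next we linearize the identity for $\mub g^{-1}$ and contract it with the trace-free tensor $H^\flat$:
\[
H^\flat(\dot Y^i,\p_iX)+H^\flat(Y^i,\p_i\dot X)\doteq\mub\,\dot g^{\alpha\beta}H^\flat_{\alpha\beta}.
\]
Finally, linearizing $g^{-1}(\Nb,\Nb)=0$ gives $\Nb\cdot\dot Y^\ub\doteq\dot g(\Nb,\Nb)$. Combining these three identities, we find
\[
Y^i\cdot\big(\p_i\dot\Psi-H^\flat\p_i\dot X\big)\doteq\fb\cdot\dot V .
\]
The left-hand side differs from $Y^i\cdot\p_i\zeta=2\Omega(-\Lb\cdot D\zeta+\mub h^{AB}X_B\cdot\p_A\zeta)$ by a term $\fb\cdot\dot V$. Moving $\Lb$ and $X_B$ under the derivatives produces further terms of the same kind. This proves \eqref{E:z}.
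\end{proof}

\begin{corollary}\label{C:mua}
A geometric solution satisfies
\begin{equation}\label{E:mua}
D\mu=G\mub a+\fb\mu,\qquad Da=\fb\mu+\fb a .
\end{equation}
Moreover, $\p_u\p_\ub V$ is a smooth function of $\nabla^{\le2}V$, $\nabla^{\le1}\p_uV$, and $\nabla^{\le1}\p_\ub V$.
\end{corollary}

\begin{proof}
Take $\dot V=\p_uV$. If $\Phi$ vanishes on the solution, then $\dot\Phi=\p_u\Phi=0$, so $\doteq$ becomes equality. By \eqref{E:X} and \eqref{E:a}, we have $\xi=\mu$, $z=a$, and $\xib=\zb=0$, $q=0$. Lemma~\ref{L:transport} and \eqref{E:G} now give \eqref{E:mua}. The last claim follows by applying $\p_\ub$ to the formulas for $\p_uX$ and $\p_u\Psi$.
\end{proof}

\subsection{The Wave Part}

\begin{lemma}\label{L:wave}
We have
\begin{align}
Dq_A-\p_AP&\doteq-\p_A(\mub\beta^B)\,q_B,\label{E:q}\\
\Db P-\mu\mub h^{AB}\p_Aq_B&\doteq\fc_1P+\fc_2\Pb+\fc_3\cdot q .\label{E:P}
\end{align}
With constants that depend only on $M$ and $\|V\|_2$,
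\begin{equation}\label{E:c}
|\fc_1|\lesssim1,\qquad|\fc_2|\lesssim|\ab|+\sqrt{\mub},\qquad|\fc_3|\lesssim\mu|\ab|+\mub+\sqrt{\mu\mub}.
\end{equation}
\end{lemma}

\begin{proof}
The coefficients $\Phi_{ij}:=\p_i\Psi\cdot\p_jX-\p_j\Psi\cdot\p_iX$ vanish because $H$ is symmetric. Direct differentiation gives $\p_i\psi_j-\p_j\psi_i=\dot\Phi_{ij}$, so $d\psi\doteq0$. Evaluating this on $(D,\p_A)$ gives \eqref{E:q}. Evaluating it on $(D,\Db)$ gives
\begin{equation}\label{E:curl}
D\Pb\doteq\Db P+\omega^Aq_A,\qquad\text{where }\omega^A\p_A:=[D,\Db].
\end{equation}

Next let $\Phi:=\det(dX)\,\p_\alpha(\rho B^\alpha)$. By Cramer's rule this is a coefficient, and it vanishes on the solution. The variation of $\Psi$ at a fixed Cartesian point is $\dot\Psi-H\dot X$, whose pullback by $X$ is $\psi$. Therefore
\[
\dot\Phi=\det(dX)\,\p_\alpha\big(g^{\alpha\beta}(\dot\Psi-H\dot X)_\beta\big)=\p_i\big(\det(dX)\,g^{ij}\psi_j\big).
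\]
By \eqref{E:frame}, with $\Pi:=\ell\Omega$,
\[
\det(dX)\,g^{ij}\p_i\otimes\p_j=\Pi\big(-D\otimes\Db-\Db\otimes D+2\mu\mub h^{AB}\p_A\otimes\p_B\big).
\]
It follows that
\[
D(\Pi\Pb)+\Db(\Pi P)+\Pi\,\p_A(\mub\beta^A)\Pb+\Pi\,\p_A(\mu\betab^A)P\doteq2\p_A\big(\Pi\mu\mub h^{AB}q_B\big).
\]
Eliminating $D\Pb$ with \eqref{E:curl} gives \eqref{E:P}, where
\[
\fc_2=-\tfrac12\big(D\log\Pi+\p_A(\mub\beta^A)\big),\qquad\fc_3^B=\Pi^{-1}\p_A\big(\Pi\mu\mub h^{AB}\big)-\tfrac12\omega^B,
\]
and $\fc_1$ is the conjugate of $\fc_2$.

By \eqref{E:glaeser}, we have $|\nabla\mu|\lesssim\sqrt\mu$ and $|\nabla\mub|\lesssim\sqrt{\mub}$. With \eqref{E:X} and \eqref{E:a}, this gives
\begin{equation}\label{E:Dp}
|\p_\ub\pp|+|D\pp|\lesssim|\ab|+\sqrt{\mub}.
\end{equation}
Reducing the identity $\omega^AX_A=D(\mu\Lb)-\Db(\mub L)$ modulo $L$ and $\Lb$ gives $|\omega|\lesssim\mu|D\pp|+\mub|\Db\pp|$. These bounds imply \eqref{E:c}.
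\end{proof}

\section{Pointwise Estimates along the Rays}\label{S:pointwise}

In this section $V$ is a geometric solution on a triangle with apex $(u_1,\ub_1)$, and $\|V\|_2\le K_*$. All constants depend only on $M$ and $K_*$. By \eqref{E:mua},
\begin{equation}\label{E:mixed}
|\p_\ub\mu|=|\p_u\mub|\le C(\mu+\mub).
\end{equation}

\begin{lemma}[Time is comparable to width]\label{L:time}
At a point of width $\eta$, we have $\eta/C\le t\le C\eta$.
\end{lemma}

\begin{proof}
We may take the point to be the apex. Fix $y$, and let $r_1<r_2$ correspond to the ends of the base. Integrating \eqref{E:X} along the other two sides gives $|x-f(r_1,y)|+|x-f(r_2,y)|\lesssim t$ at the apex. Hence $\eta\lesssim t$.

Let $w:=e^{-2C(u+\ub)}$, with $C$ as in \eqref{E:mixed}. Then $\p_u(w\mub)+\p_\ub(w\mu)\le0$. Integrating over the triangle gives $t\lesssim\int_{\rm base}(\mu+\mub)\,ds\lesssim\eta$ at the apex.
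\end{proof}

We define the remaining times
\[
R:=t(u,\ub_1,y)-t(u,\ub,y)\ge0,\qquad\Rb:=t(u_1,\ub,y)-t(u,\ub,y)\ge0 .
\]
By \eqref{E:tilt},
\begin{equation}\label{E:DtDR}
\tfrac12\mub\le Dt\le2\mub,\qquad\tfrac12\mub\le-DR\le2\mub .
\end{equation}

\begin{lemma}[Riccati estimates]\label{L:riccati}
Suppose that $t\le1$ on the triangle. Then
\begin{equation}\label{E:riccati}
-\frac CR\le Q\le\frac Ct .
\end{equation}
If in addition $Q\ge-\kappa'$ on the base, with $\kappa'\ge1$, then $Q\ge-C\kappa'$ wherever $t\le1/(C\kappa')$.
\end{lemma}

\begin{proof}
By \eqref{E:mua}, $DQ=-G\mub Q^2+O(1+|Q|)$. We follow an integral curve of $D$, whose parameter length is at most $3$. Since $DQ\le C(1+|Q|)$, there is a constant $K_0$ with two properties: once $Q\le1$, it stays at most $K_0$, and once $Q\le-K_0$, it stays at most $-1$.

On an arc from $o$ to $o'$ along which $|Q|\ge1$, we have $D(1/Q)=G\mub+O(1)/Q$. An integrating factor and \eqref{E:DtDR} give
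\begin{equation}\label{E:1overQ}
\frac1{Q(o')}=\frac{\theta_1}{Q(o)}+\theta_2\big(t(o')-t(o)\big),\qquad\theta_1,\theta_2\in[C^{-1},C].
\end{equation}

If $Q(o')>K_0$, then we may take $o$ on the base, and we obtain $1/Q(o')\ge t(o')/C$. If $Q(o)\le-K_0$, then we may take $o'$ on $\{\ub=\ub_1\}$. The left-hand side of \eqref{E:1overQ} is then negative, so $R(o)\le4(t(o')-t(o))\lesssim1/|Q(o)|$. This proves \eqref{E:riccati}.

For the last claim, suppose that $Q(o')<-1$. Let $o$ be the last earlier point with $Q=-1$, or the base point if there is none. Then \eqref{E:1overQ} gives $1/Q(o')\le-1/(C\kappa')+Ct(o')$, which suffices.
\end{proof}

The next lemma says that $R$ cannot grow quickly in the \emph{other} null direction.

\begin{lemma}\label{L:R}
There are constants $t_*\in(0,1]$ and $C_*$ such that, if $t\le t_*$ on the triangle, then for all $\eps\in(0,1]$,
\begin{equation}\label{E:R}
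\frac{2Ga_-}{\mu+\eps}\le\frac{C_*}{R+\eps},\qquad\frac{\Db R}{R+\eps}\le C_*\Big(1+\frac\mu{t+\eps}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Since $a$ and $\ab$ are bounded, \eqref{E:riccati} and its conjugate give
\[
a_-(R+\eps)\lesssim\mu+\eps,\qquad\ab_+(t+\eps)\lesssim\mub+\eps .
\]
The first of these is the first claim.

For the second claim, note that $\Db R=0$ at $\ub=\ub_1$, and that
\[
-\p_\ub\Db R=\Db\mub-\p_\ub(\mu\betab^A)\,\p_AR .
\]
By the conjugate of \eqref{E:mua}, $\Db\mub=\Gb\mu\ab+O(\mub)$. Together with \eqref{E:Dp} and the identity $\p_\ub\mu=\Db\mub-\mu\betab^A\p_A\mub$, this gives $|\p_\ub(\mu\betab)|\lesssim\mu|\ab|+\sqrt{\mub}$. By \eqref{E:glaeser}, $|\nabla R|\lesssim\sqrt R\le\sqrt{t_*}$. Hence, if $t_*$ is small,
\[
-\p_\ub\Db R\le\Gb\mu(\ab+|\ab|)+C(\mub+R)\lesssim\frac{\mu(\mub+\eps)}{t+\eps}+\mub+R .
\]
Fix $(u,y)$ and let $\ub'\in[\ub,\ub_1]$. By \eqref{E:mixed} and Gr\"onwall's inequality, $\mu(\ub')\lesssim\mu(\ub)+t(\ub')-t(\ub)$. Therefore
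\[
\frac{\mu(\ub')}{t(\ub')+\eps}\lesssim1+\frac{\mu(\ub)}{t(\ub)+\eps}.
\]
We now integrate in $\ub'$, using $\int_\ub^{\ub_1}\mub\,d\ub'=R(\ub)$ and $R(\ub')\le R(\ub)$.
\end{proof}

\section{A Priori Estimates in Thin Triangles}\label{S:thin}

\begin{proposition}\label{P:thin}
There are constants $C_l$, depending only on $M$ and $l$, with the following property. Let $2\le k\le k_0-3$ and $K>0$. There is $\delta_1=\delta_1(M,k,K)>0$ such that every geometric solution on a triangle of width at most $\delta_1$ with $\|V\|_{k+6}\le K$ satisfies
\[
\|V\|_l\le C_l\quad(1\le l\le k),\qquad\operatorname{dist}(\pp,\PP_0)\le\tfrac12\operatorname{dist}(\p\PP,\PP_0).
\]
\end{proposition}

\begin{proof}
We write $o(1)$ for quantities that tend to zero with the width, uniformly for fixed $M,k,K$. Let $r_1:=r(-u_1)$. Integrals in $u$ or $\ub$ are taken along any coordinate segment of the triangle.

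\medskip\noindent\textbf{Step 1: The tori stay close to one leaf.}
By Lemma~\ref{L:time} and \eqref{E:X}, the functions $t$ and $x-f(r_1,\cdot)$ are $o(1)$ in $C^0$. Since $\mub=\p_\ub t>0$, we also have $\int\|\mub\|_{L^1(\T^2)}\,d\ub=o(1)$, and likewise for $\mu$. Interpolating with the bound $K$ and applying H\"older's inequality, we get
\begin{equation}\label{E:small}
\big\|\big(t,\,x-f(r_1,\cdot)\big)\big\|_{C^{k+5}}+\int\|\mub\|_{C^{k+5}}\,d\ub+\int\|\mu\|_{C^{k+5}}\,du=o(1).
\end{equation}

\medskip\noindent\textbf{Step 2: Riemann invariants.}
Put $\nu_1:=\nu(r_1,y)$, and let $\tau_A:=\p_A(f(r_1,y),y)$ be the tangent vectors of that leaf. The functions
\[
\II_+:=(v\cdot\nu_1+\sigma,\ v\cdot\tau_1,\ v\cdot\tau_2),\qquad\II_-:=v\cdot\nu_1-\sigma
\]
are coordinates on the space of states, and they depend smoothly on $y$. When $(\nabla t,\nabla x)=(0,\nabla f(r_1,y))$, the vectors $\Nb_\Sigma$ and $-N_\Sigma$ are positive multiples of $\nu_1$. In that case, \eqref{E:polar} shows that $d\II_+$ annihilates $\Nb$ and that $d\II_-$ annihilates $N$. Hence \eqref{E:a} gives
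\begin{equation}\label{E:I}
\p_\ub\II_+=\ab\,\Xi_++\mub\,\Xi_+',\qquad\p_u\II_-=a\,\Xi_-+\mu\,\Xi_-'.
\end{equation}
Here $\Xi_\pm'$ are smooth functions of $(\pp,\nabla\Psi,y)$, and $\Xi_\pm$ are smooth functions of $(\pp,y)$ that vanish when $(\nabla t,\nabla x)=(0,\nabla f(r_1,y))$. By \eqref{E:small}, both $\Xi_\pm$ and $\p_\Psi\Xi_\pm$ are $o(1)$ in $C^{k+4}$. Thus
\begin{equation}\label{E:I1}
\int\|\p_\ub\II_+\|_{C^{k+3}}\,d\ub+\int\|\p_u\II_-\|_{C^{k+3}}\,du=o(1).
\end{equation}
So, up to $o(1)$ in $C^{k+3}$, $\II_+(u,\ub)$ equals its initial value at $s=-u$, and $\II_-(u,\ub)$ equals its initial value at $s=\ub$. By (D1) and (D3), $\pp$ lies within $o(1)$ of $\PP_0$. For $l\le k$, the $C^{l+3}$ norm of $V$ is bounded in terms of $M$ and $l$ alone.

\medskip\noindent\textbf{Step 3: Total variation.}
Apply $\p_u$ to the first equation in \eqref{E:I}, and $\p_\ub$ to the second. By \eqref{E:mua}, the functions $\p_u\ab$ and $\p_\ub a$ are bounded in $C^{k+3}$ in terms of $K$, and $\p_u\mub=\p_\ub\mu$ is a combination of $\mu$ and $\mub$ whose coefficients are bounded in the same way. Also, $\p_u\nabla X=\nabla(\mu\eb)$ and $\p_\ub\nabla X=\nabla(\mub e)$. Therefore
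\[
\|\p_u\p_\ub\II_\pm\|_{C^{k+3}}\le o(1)+C(M,k,K)\big(\|\mu\|_{C^{k+4}}+\|\mub\|_{C^{k+4}}\big).
\]
By \eqref{E:small}, the integral of the left-hand side over the triangle is $o(1)$. Hence $\int\|\p_\ub\II_-\|_{C^{l+3}}\,d\ub$ and $\int\|\p_u\II_+\|_{C^{l+3}}\,du$ are bounded by the corresponding integrals over the base, plus $o(1)$. With \eqref{E:Dk}, \eqref{E:small}, and \eqref{E:I1}, this gives
\begin{equation}\label{E:TV}
\|V\|_{C^{l+3}}+\int\|\p_\ub V\|_{C^{l+3}}\,d\ub+\int\|\p_uV\|_{C^{l+3}}\,du\le C(M,l)\qquad(l\le k).
\end{equation}

\medskip\noindent\textbf{Step 4: The transversal derivatives.}
The equations \eqref{E:mua} form a linear transport system for $(\mu,a)$. Its velocity $\mub\beta$ and its zeroth-order coefficients are all of type $\fb$, and \eqref{E:TV} gives $\int\|\fb\|_{C^l}\,d\ub\le C(M,l)$. The $C^l$ estimate for transport equations and \eqref{E:Dk} then give $\|(\mu,a)\|_{C^l}\le C(M,l)$. The same holds for $(\mub,\ab)$. We conclude by \eqref{E:X} and \eqref{E:a}.
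\end{proof}

\section{Energy Estimates and the Gain of Tangential Derivatives}\label{S:energy}

\begin{proposition}\label{P:gain}
Given $K_*$, let $t_*$ be as in Lemma~\ref{L:R}. There is an integer $J=J(M,K_*)$ with the following property. Let $V$ be a geometric solution on a triangle, with $\|V\|_2\le K_*$ and $t\le t_*$. Then for every $k\ge J$, the norm $\|V\|_{2k-J}$ is bounded by a constant that depends only on $M$, $K_*$, $k$, and upper bounds for $\|V\|_k$ and $\DD_{2k}$.
\end{proposition}

The proof occupies this section. Implicit constants may depend on the quantities just listed. They never depend on lower bounds for $\mu$ or $\mub$.

\subsection{Paralinearization}
Let $(\Delta_j)_{j\ge0}$ be a Littlewood--Paley decomposition on $\T^2$. Put $S_j:=\sum_{i\le j}\Delta_i$, so that $S_j=0$ for $j<0$, and define the paraproduct
\[
T_bF:=\sum_jS_{j-3}b\,\Delta_jF .
\]
The variables $u,\ub$ are parameters. We use the following standard facts \cite{Bo,Mey,Me08}.
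\begin{enumerate}
\item[(B1)] If $b$ is bounded, then $T_b$ is bounded on every Sobolev and every H\"older--Zygmund space.
\item[(B2)] Let $w=(w_1,w_2,\dots)$ be a finite family that is bounded in $C^n$, $n\ge2$, and let $F$ be smooth. Then $F(w)-\sum_iT_{\p_iF(w)}w_i$ and $T_{w_1}T_{w_2}w_3-T_{w_1w_2}w_3$ are bounded in $C^{2n-1}$.
\item[(B3)] For real $b$ and $F$, and any $s$, we have $|\langle T_b\p_AF,F\rangle_{H^s}|\le C_s\|b\|_{C^1}\|F\|_{H^s}^2$.
\end{enumerate}

Only finitely many coefficients occur in our identities. By Corollary~\ref{C:mua}, they are all bounded in $C^{k-j_0}(\T^2)$ for an absolute integer $j_0$. We write $F\approx F'$ if $F-F'$ is bounded in $C^{2k-J_0}(\T^2)$, uniformly in $(u,\ub)$, where $J_0$ is a sufficiently large absolute integer.

\begin{lemma}\label{L:transfer}
Suppose that $\sum\fc\,\p(\fc'\cdot\dot V)\doteq0$. Here the sum is finite, each $\p$ is one of $\mathrm{Id},\p_u,\p_\ub,\p_A$, and in each term $\fc$, $\fc'$, and $\p\fc'$ are coefficients. Then $\sum T_\fc\,\p(T_{\fc'}\cdot V)\approx0$.
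\end{lemma}

\begin{proof}
Expand the given operator as $\sum_\alpha\fc_\alpha\cdot\p^\alpha\dot V$. Paraproducts obey the Leibniz rule exactly, so by (B2) the expression in the conclusion is $\approx\sum_\alpha T_{\fc_\alpha}\cdot\p^\alpha V$. By hypothesis, the operator equals a finite sum $\sum\fc''\dot\Phi$ in which each $\Phi$ vanishes on the solution. Equal differential operators have equal coefficients, so $\fc_\alpha=\sum\fc''\Phi_\alpha$, where $\Phi_\alpha$ is the derivative of $\Phi$ with respect to $\p^\alpha V$. Both parts of (B2), together with (B1), now give
\[
\sum_\alpha T_{\fc_\alpha}\cdot\p^\alpha V\approx\sum T_{\fc''}\sum_\alpha T_{\Phi_\alpha}\cdot\p^\alpha V\approx\sum T_{\fc''}\Phi=0.\qedhere
\]
\end{proof}

Each of $\xi,\xib,z,\zb,q,P,\Pb$ in \eqref{E:unknowns} has the form $\fc'\cdot\dot V$. \emph{In the rest of this section, these letters denote the corresponding functions $T_{\fc'}\cdot V$.} The coefficient $\fc'$ for $P$ does not involve $\p_uV$, so $\p_u\fc'$ is a coefficient. Those for $\xi,z,q$ involve neither $\p_uV$ nor $\p_\ub V$. Lemma~\ref{L:transfer} therefore applies to \eqref{E:recover}--\eqref{E:z}, \eqref{E:q}, and \eqref{E:P}. It yields the following equations and their conjugates:
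\begin{align}
\p_uP+T_{\mu\betab^A}\p_AP-T_{\mu\mub h^{AB}}\p_Aq_B&\approx T_{\fc_1}P+T_{\fc_2}\Pb+T_{\fc_3}\cdot q,\label{E:paraP}\\
\p_\ub q_A+T_{\mub\beta^B}\p_Bq_A-\p_AP&\approx T_\fc\cdot q,\label{E:paraq}\\
(\p_\ub+T_{\mub\beta^A}\p_A)(\xi,z)&\approx T_\fc\cdot\nabla q+T_\fc\cdot V,\label{E:paraz}\\
V&\approx T_\fc\cdot(\xi,\xib,z,\zb,q).\label{E:paraV}
\end{align}

\subsection{Localization in Frequency}
Fix $j\ge0$ and put
\[
\Lambda:=2^j,\qquad\eps:=\Lambda^{-2},\qquad m:=\sqrt{\mu+\eps},\qquad\mb:=\sqrt{\mub+\eps},\qquad\mathfrak r:=\Lambda^{J_0-2k}.
\]
For a function $F$, let $F_j:=\Delta_jF$ and
\[
F_j^*(y):=\sum_{|i-j|\le3}\int_{\T^2}\Lambda^2(1+\Lambda|y-y'|)^{-n_*}|F_i(y')|\,dy' .
\]
The exponent $n_*$ is fixed in \eqref{E:A} below. The kernel bounds for the $\Delta_i$ give $|F_j|+\Lambda^{-1}|\nabla F_j|\lesssim F_j^*$.

We call a function $w$ on $\T^2$ \emph{temperate} if $w\gtrsim\Lambda^{-3}$ and $w(y')\lesssim w(y)(1+\Lambda|y-y'|)^3$. By \eqref{E:glaeser}, the functions $m$, $\mb$, and $|\ab|+\mb$ are uniformly Lipschitz in $y$. They are also at least $\Lambda^{-1}$. Hence sums of products of at most three of them are temperate.

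\begin{lemma}\label{L:local}
Let $b$ be bounded in $C^4$, and let $w$ be temperate. If $|b|\lesssim w$, then $|\Delta_jT_bF|\lesssim wF_j^*$. If $|\nabla b|\lesssim w$, then $|\Delta_jT_b\p_AF-b\,\p_AF_j|\lesssim wF_j^*$.
\end{lemma}

\begin{proof}
We have $\Delta_jT_bF=\sum_{|i-j|\le3}\Delta_j(S_{i-3}b\,F_i)$. The kernel $\mathcal K$ of $\Delta_j$ satisfies
\[
|\mathcal K(y)|+\Lambda^{-1}|\nabla\mathcal K(y)|\lesssim\Lambda^2(1+\Lambda|y|)^{-n_*-4}.
\]
The function $S_{i-3}b-b$ is $O(\Lambda^{-4})$, and its gradient is $O(\Lambda^{-3})$. So in both claims we may replace $S_{i-3}b$ by $b$, with an error $O(\Lambda^{-3}F_j^*)$. The first claim then follows from the kernel bound. In the second claim, what remains is
\[
\sum_{|i-j|\le3}\int\mathcal K(y-y')\big(b(y')-b(y)\big)\p_AF_i(y')\,dy' .
\]
We integrate by parts and use $|\nabla b(y')|+\Lambda|b(y')-b(y)|\lesssim w(y)(1+\Lambda|y-y'|)^4$.
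\end{proof}

We apply $\Delta_j$ to \eqref{E:paraP} and \eqref{E:paraq}. For the principal term, we note that
\[
|\nabla(\mu\mub h)|\lesssim m\mb,\qquad\Lambda\,|m^2\mb^2-\mu\mub|\lesssim\Lambda^{-1}(m^2+\mb^2)\lesssim m\mb .
\]
With Lemma~\ref{L:local} and \eqref{E:c}, we obtain the following pointwise inequalities and their conjugates:
\begin{align}
\big|\Db P_j-m^2\mb^2h^{AB}\p_Aq_{j,B}\big|&\lesssim P_j^*+(|\ab|+\mb)\Pb_j^*+\big(m^2|\ab|+\mb^2+m\mb\big)q_j^*+\mathfrak r,\label{E:dyP}\\
\big|Dq_j-\nabla P_j\big|&\lesssim q_j^*+\mathfrak r .\label{E:dyq}
\end{align}

\subsection{The Energy Inequality}
Write $|q|_h^2:=h^{AB}q_Aq_B$, and define
\begin{gather*}
E:=\frac{P_j^2}{\mb^2}+\mb^2|q_j|_h^2,\qquad\Eb:=\frac{\Pb_j^2}{m^2}+m^2|q_j|_h^2,\qquad\mathcal F^A:=2h^{AB}\big(m^2P_j+\mb^2\Pb_j\big)q_{j,B},\\
E^*:=\frac{(P_j^*)^2}{\mb^2}+\frac{(\Pb_j^*)^2}{m^2}+(m^2+\mb^2)(q_j^*)^2 .
\end{gather*}
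Then $E+\Eb\lesssim E^*$ and $|\mathcal F|\lesssim m\mb\sqrt{E\Eb}$.

\begin{lemma}\label{L:energy}
We have
\begin{equation}\label{E:energy}
\Db E+D\Eb-\p_A\mathcal F^A\le\frac{2\Gb\mu\ab_-}{\mb^2}E+\frac{2G\mub a_-}{m^2}\Eb+C\big(E^*+\Lambda^2\mathfrak r^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E_1$ and $\mathcal E_2$ be the expressions inside the absolute values on the left of \eqref{E:dyP} and \eqref{E:dyq}. The product rule gives
\begin{align*}
&\Db\Big(\frac{P_j^2}{\mb^2}\Big)+D\big(m^2|q_j|_h^2\big)-2\p_A\big(m^2h^{AB}P_jq_{j,B}\big)\\
&\quad=-\frac{\Db\mub}{\mb^4}P_j^2+\frac{2P_j\mathcal E_1}{\mb^2}+2m^2h(q_j,\mathcal E_2)+D(m^2h)(q_j,q_j)-2\p_A(m^2h^{AB})P_jq_{j,B}.
\end{align*}
We call a term harmless if it is $O(E^*+\Lambda^2\mathfrak r^2)$. The last three terms are harmless, because $|D(m^2h)|\lesssim m^2+\mb^2$ by \eqref{E:mua} and $|\nabla(m^2h)|\lesssim m$ by \eqref{E:glaeser}. By the conjugate of \eqref{E:mua}, the first term equals $-\Gb\mu\ab P_j^2/\mb^4$ plus a harmless term.

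In the second term, the contributions of \eqref{E:dyP} that do not contain $|\ab|$ are harmless. For the remaining two we use Young's inequality and the positive lower bound for $\Gb$:
\[
C|\ab|\frac{|P_j|}{\mb^2}\big(\Pb_j^*+m^2q_j^*\big)\le\Gb\,m^2|\ab|\frac{P_j^2}{\mb^4}+C'|\ab|\Big(\frac{(\Pb_j^*)^2}{m^2}+m^2(q_j^*)^2\Big).
\]
The last term is harmless. In the first term on the right we may replace $m^2$ by $\mu$, with a harmless error, because $\eps\le\mb^2$. What is left in total is
\[
\Gb\mu(|\ab|-\ab)\frac{P_j^2}{\mb^4}\le\frac{2\Gb\mu\ab_-}{\mb^2}E .
\]
Adding the conjugate inequality proves \eqref{E:energy}.
\end{proof}

\subsection{The Weight}
Let $C_*$ be a constant for which \eqref{E:R} and its conjugate hold. We set
\begin{equation}\label{E:A}
A_1:=2C_*+2,\qquad A_2:=2A_1C_*+2,\qquad n_*:=4A_1+2A_2+5 .
\end{equation}
These numbers depend only on $M$ and $K_*$. For a large constant $\Gamma$, define
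\[
W:=-A_1\log(R+\eps)-A_1\log(\Rb+\eps)+A_2\log(t+\eps)+\Gamma(u+\ub).
\]
If $\Gamma\ge2A_1C_*+4$, then \eqref{E:DtDR}, Lemma~\ref{L:R}, and their conjugates give
\begin{align*}
DW-\frac{2G\mub a_-}{m^2}&\ge\Thb:=\frac{\mb^2}{R+\eps}+\frac{\mb^2}{t+\eps}+\frac\Gamma2,\\
\Db W-\frac{2\Gb\mu\ab_-}{\mb^2}&\ge\Theta:=\frac{m^2}{\Rb+\eps}+\frac{m^2}{t+\eps}+\frac\Gamma2 .
\end{align*}
Until $\Gamma$ is fixed, implicit constants do not depend on it. Applying \eqref{E:glaeser} to $R$, $\Rb$, and $t$ gives
\[
m^2\mb^2|\nabla W|^2\lesssim\Theta+\Thb\le4\Gamma^{-1}\Theta\Thb .
\]
Hence, for large $\Gamma$, we have $|\mathcal F^A\p_AW|\le\frac12(\Theta E+\Thb\Eb)$.

We multiply \eqref{E:energy} by $e^{-W}$ and integrate over the triangle with respect to $du\,d\ub\,dy$. The divergences of $D$ and $\Db$ for this measure are bounded. On the base, $|P_j|+|\Pb_j|+|q_j|\lesssim\Lambda^{-2k}$, because $V$ is bounded in $C^{2k}$ there. Also, $e^{-W}\lesssim\Lambda^{2A_2}$. With
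\[
I_j:=\iiint e^{-W}(E+\Eb),\qquad\mathbb F_j:=\iint_{u=u_1}e^{-W}E\,d\ub\,dy+\iint_{\ub=\ub_1}e^{-W}\Eb\,du\,dy,
\]
we obtain
\begin{equation}\label{E:integrated}
\mathbb F_j+\frac\Gamma4I_j\lesssim\iiint e^{-W}E^*+\Lambda^{2A_2+2+2J_0-4k}.
\end{equation}

The square roots of $R+\eps$, $\Rb+\eps$, and $t+\eps$ are uniformly Lipschitz in $y$ and at least $\Lambda^{-1}$. So each of the four weights $w=e^{-W}m^{\pm2}$, $e^{-W}\mb^{\pm2}$ satisfies
\[
w(y)\lesssim w(y')(1+\Lambda|y-y'|)^{n_*-3}.
\]
These weights change by a bounded factor when $j$ changes by at most $3$. The Cauchy--Schwarz inequality in the definition of $F_j^*$ therefore gives $\iiint e^{-W}E^*\lesssim\sum_{|i-j|\le3}I_i$.

Let $s_0:=2k-J_0-A_2-2$. We multiply \eqref{E:integrated} by $2^{2s_0j}$ and sum over $j$. All sums are finite because $V$ is smooth. We now fix $\Gamma$ so large that the terms $I_i$ are absorbed by the left-hand side. This gives $\sum_j2^{2s_0j}\mathbb F_j\lesssim1$. Since $e^{-W}\gtrsim\Lambda^{-4A_1}$ and $\Lambda^{-1}\le m,\mb\lesssim1$, we conclude that
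\begin{equation}\label{E:flux}
\int\|(P,q)\|_{H^{s_1}}^2\,d\ub+\int\|(\Pb,q)\|_{H^{s_1}}^2\,du\lesssim1,\qquad s_1:=s_0-2A_1-1 .
\end{equation}
Here the integrals are taken along the two sides that meet at the apex. Every point of the triangle is the apex of a smaller triangle that satisfies the same hypotheses. Hence \eqref{E:flux} holds along every coordinate segment.

\subsection{Proof of Proposition~\ref{P:gain}}
Integrating \eqref{E:paraq} in $\ub$ and using \eqref{E:flux}, we find $\sup\|q\|_{H^{s_1-1}}\lesssim1$.

Next we insert \eqref{E:paraV} into \eqref{E:paraz} and its conjugate. Let $\mathcal N(\tau)$ be the supremum of $\|(\xi,\xib,z,\zb)\|_{H^{s_1-2}}$ over $\{u+\ub\le\tau\}$. By (B1) and (B3),
\[
\mathcal N(\tau)\lesssim1+\int_0^\tau\mathcal N(\tau')\,d\tau' .
\]
Gr\"onwall's inequality and \eqref{E:paraV} give
\begin{equation}\label{E:Vhigh}
\sup\|V\|_{H^{s_1-2}}\lesssim1 .
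\end{equation}

It remains to estimate $Z:=(\mu,a)$. Because $\fb$ is linear in $\nabla^{\le1}\p_\ub V$, the system \eqref{E:mua} has the form
\[
\p_\ub Z+\mathcal L(\nabla^{\le2}V,Z,\nabla Z)\cdot\p_\ub\nabla^{\le1}V=0
\]
with $\mathcal L$ smooth. The derivative of the left-hand side with respect to $\p_AZ$ is the scalar $\mub\beta^A$. By (B2),
\[
\p_\ub Z+T_{\mub\beta^A}\p_AZ+T_\fc\cdot Z+T_\fc\cdot\nabla^{\le2}V+T_{\mathcal L}\cdot\p_\ub\nabla^{\le1}V\approx0 .
\]
We remove the last term by setting $Z':=Z+T_{\mathcal L}\cdot\nabla^{\le1}V$. The function $\p_\ub\mathcal L$ is a coefficient, so it is bounded. By \eqref{E:Vhigh},
\[
\big\|\p_\ub Z'+T_{\mub\beta^A}\p_AZ'+T_\fc\cdot Z'\big\|_{H^{s_1-4}}\lesssim1 .
\]
By (B3) and Gr\"onwall's inequality, $Z'$ is bounded in $H^{s_1-4}$, and hence so is $Z$. The same holds for $(\mub,\ab)$. By \eqref{E:X}, \eqref{E:a}, and \eqref{E:Vhigh}, the functions $\p_uV$ and $\p_\ub V$ are bounded in $H^{s_1-4}$ as well. Sobolev embedding proves the proposition for any sufficiently large $J\ge J_0+A_2+2A_1+10$. \qed

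\section{The Continuation Criterion and the Proofs of the Main Theorems}\label{S:main}

\subsection{Existence and Continuation in Double-Null Coordinates}

\begin{theorem}[Only the collapse of a foliation stops the solution]\label{T:geo}
There is $\delta=\delta(M)>0$ with the following property. Consider smooth $M$-admissible data. Let $\eta_*\in(0,\delta]$ be the supremum of those $\eta\le\delta$ for which a geometric solution exists on $\St_\eta$. This solution is unique, and the following hold.
\begin{enumerate}
\item $V$ extends smoothly to the closed strip $\St_{\eta_*}$. For each $l$, we have $\|V\|_l\le C(M,l)$ there, provided that the labels are chosen with $k_0$ large enough in terms of $M$ and $l$.
\item If $\eta_*<\delta$, then $\mu\mub=0$ at some point of width $\eta_*$. As one approaches any such point from smaller widths, $\dive v\to-\infty$.
\end{enumerate}
\end{theorem}

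A change of $k_0$ only relabels the characteristic hypersurfaces, so it does not affect $\eta_*$.

\begin{proof}
\textbf{Step 1: Local theory.}
Suppose that a geometric solution is given on $\St_\eta$, with $\pp$ in the interior of $\PP$. The conormal to the upper boundary of the strip is a positive combination of $N$ and $\Nb$. So this boundary is immersed as a spacelike hypersurface. Near each of its points, the classical local theory for the wave equation \eqref{E:wave} and for the eikonal equation extends $\Psi$, $u$, and $\ub$ smoothly and uniquely. By uniqueness, the local extensions agree as functions of $(u,\ub,y)$. Outside a compact set the flow is constant and $V$ is affine. Hence the solution extends uniquely to a wider strip. The same argument starts the solution from $t=0$.

\medskip\noindent\textbf{Step 2: Choice of the constants.}
Let $K_*:=C_2$, with $C_2$ from Proposition~\ref{P:thin}. This fixes $t_*$ and $J$. Let $k:=J+6$ and $k_0\ge2k$, so that $2k-J=k+6$. Let $K_1$ be the bound for $\|V\|_{k+6}$ that Proposition~\ref{P:gain} gives when $\|V\|_k\le C_k$. Let $K$ be twice the larger of $K_1$ and the bound \eqref{E:Dk} for $\DD_{k+6}$. Finally, choose $\delta\le\min(1,\delta_1(M,k,K))$ so small that, by Lemma~\ref{L:time}, $\|V\|_2\le K_*$ implies $t\le t_*$ on $\St_\delta$. All of these numbers depend only on $M$.

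\medskip\noindent\textbf{Step 3: The bootstrap argument.}
Suppose that $\|V\|_{k+6}\le K$ on $\St_\eta$ for some $\eta<\eta_*$. On every triangle in $\St_\eta$, Proposition~\ref{P:thin} gives $\|V\|_2\le K_*$ and $\|V\|_k\le C_k$. Proposition~\ref{P:gain} then gives $\|V\|_{k+6}\le K/2$. The norm on $\St_\eta$ is continuous in $\eta$ and is at most $K/2$ at $\eta=0$. Hence it is at most $K/2$ for all $\eta<\eta_*$, and $\pp$ stays away from $\p\PP$.

Since $2l-J>l$ for $l>J$, repeated use of Proposition~\ref{P:gain} bounds every $\|V\|_l$, uniformly for $\eta<\eta_*$. Each bound involves finitely many of the $\DD_i$. By \eqref{E:Dk}, it depends only on $M$ and $l$ if $k_0$ is large enough.

\medskip\noindent\textbf{Step 4: Smoothness up to the boundary.}
In this step the bounds may depend on the particular data. Suppose that all $(u,\ub)$-derivatives of $V$ of order at most $n$ are bounded in every $C^l(\T^2)$. This holds for $n=1$. By Corollary~\ref{C:mua}, the mixed derivatives of order $n+1$ are then bounded in the same spaces. Applying $\p_u^n$ to \eqref{E:mua} gives a linear transport system for $\p_u^n(\mu,a)$, whose coefficients and sources involve only derivatives that are already bounded. So $\p_u^{n+1}V$ is bounded in every $C^l(\T^2)$, and likewise $\p_\ub^{n+1}V$. By induction, $V$ extends smoothly to $\St_{\eta_*}$.

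\medskip\noindent\textbf{Step 5: The alternative.}
Let $\eta_*<\delta$. If $\mu$ and $\mub$ were positive on all of $\St_{\eta_*}$, then Step 1 would contradict the definition of $\eta_*$. So one of them, say $\mu$, vanishes at a point of width $\eta_*$. Along the integral curve of $D$ through this point, $(\mu,a)$ solves the linear system \eqref{E:mua} with nonzero initial value. Hence $a\ne0$ at the point, and $|Q|=|a|/\mu\to\infty$. By \eqref{E:riccati} and its conjugate, both $Q$ and $\Qb$ are at most $C/t$. Therefore $Q\to-\infty$, and \eqref{E:H} gives
\begin{equation}\label{E:div}
\dive v=Q|N_\Sigma|^2+\Qb|\Nb_\Sigma|^2+O(1)\to-\infty.\qedhere
\end{equation}
\end{proof}

\subsection{Proof of Theorem~\ref{T:life}}\label{SS:lifeproof}
All constants now depend only on $M$. At $t=0$, the formulas \eqref{E:H} and \eqref{E:polar} give
\begin{equation}\label{E:Q0}
\p_r\RR_+=\frac{2\,\p_rf}{\ell}\,|N_\Sigma|\,Q+O(1),\qquad\p_r\RR_-=\frac{2\,\p_rf}{\ell}\,|\Nb_\Sigma|\,\Qb+O(1).
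\end{equation}

\medskip\noindent\textbf{The lower bound.}
By \eqref{E:Q0} and Lemma~\ref{L:riccati}, there is $T_0\gtrsim(1+\kappa)^{-1}$ such that
\begin{equation}\label{E:Qbounds}
-C(1+\kappa)\le Q,\Qb\le C/t\qquad\text{wherever }t\le T_0 .
\end{equation}
If $\eta_*<\delta$, then the singular point of Theorem~\ref{T:geo} must have $t\ge T_0$. By Lemma~\ref{L:time}, it follows that $\eta_*\gtrsim(1+\kappa)^{-1}$ in all cases. We can therefore choose $T=1/(C(1+\kappa))\le T_0$ such that $t>T$ at all points of width $\eta_*$.

Fix $y$ and $\tau\in[0,T]$. Since $\mu,\mub>0$, the level set $\{t=\tau\}$ meets every line of constant $u$, and every line of constant $\ub$, exactly once. Along it we have $dx=\ell\mub\,d\ub$, and $x\to\pm\infty$ at its two ends. Hence $X$ is a diffeomorphism from $\{t\le T\}$ onto $[0,T]\times\Sigma$, and $\Psi\circ X^{-1}$ is a smooth solution there. This proves $T_*\ge T$.

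\medskip\noindent\textbf{The upper bound.}
If $\kappa$ is large, then \eqref{E:Q0} shows that $Q$ or $\Qb$, say $Q$, is at most $-\kappa/C$ at some initial point. For any $\eta<\eta_*$, consider the triangle of width $\eta$ whose side $\{u=u_1\}$ starts at this point. There $R\ge\eta/C$ by Lemma~\ref{L:time}, so \eqref{E:riccati} gives $\eta\lesssim1/\kappa$. Thus $\eta_*\lesssim1/\kappa$, and $\eta_*<\delta$ if $\kappa$ is large enough. By Theorem~\ref{T:geo} and Lemma~\ref{L:time}, $\dive v$ is unbounded on a bounded part of the strip, and $t\le C/\kappa$ on the whole strip.

Suppose that the smooth Cartesian solution existed beyond the time $C/\kappa$. Local uniqueness and a continuity argument in $\eta$ would show that its pullback by $X$ agrees with $\Psi$ on every $\St_\eta$ with $\eta<\eta_*$. Then $\dive v$ would be bounded, which is a contradiction. \qed

\begin{remark}
The singular point in Theorem~\ref{T:geo} is the first one in order of width. Its Cartesian time is comparable to $T_*$, but we do not claim that the two are equal.
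\end{remark}

\subsection{Proof of Theorem~\ref{T:BV}}\label{SS:BVproof}

\noindent\textbf{Step 1: Smooth data.}
For smooth data, let $U$ be the solution on $[0,T]\times\Sigma$ from Section~\ref{SS:lifeproof}. The functions $\rho$, $1/\rho$, $v$, and $H^\flat$ are bounded. The first two bounds in \eqref{E:BVbounds} follow from \eqref{E:H} and \eqref{E:Qbounds}. The same two formulas, together with the identity in \eqref{E:div}, give
\[
|\boldsymbol\p U|\le C\dive v+C^2(1+\kappa)
\]
for a large $C$. Integrating over $\{|x-x_0|\le1\}$ gives the third bound.

\medskip\noindent\textbf{Step 2: Approximation.}
Let $U_0$ be as in the theorem. Write the one-form $v_0$ in the coordinates $(r,y)$ as $\alpha_0\,dr+\alpha_A\,dy^A$. Let $\chi_n(r)\ge0$ be a standard mollifier at scale $1/n$. We define smooth data $U_0^n$ by replacing $\alpha_i$ and $\sigma(\rho_0)$ with their convolutions in $r$ with $\chi_n$. These data satisfy (D2), and they satisfy (D1) with constants that depend only on $M$. They converge to $U_0$ boundedly and in $L^1$.

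We have $v_0\cdot\nu=\nu^i\alpha_i$, where the components $\nu^i(r,y)$ are smooth with bounded derivatives. Hence
\[
\RR_\pm^n=\chi_n*\RR_\pm+\int\chi_n(r-r')\big(\nu^i(r,y)-\nu^i(r',y)\big)\alpha_i(r',y)\,dr' .
\]
The last integral is $O(1/n)$, and its derivative in $r$ is $O(1)$. So for large $n$ the data $U_0^n$ are $M'$-admissible, with $M'$ depending only on $M$, and their compression is at most $\kappa+C$.

\medskip\noindent\textbf{Step 3: Existence.}
By Step 1, the corresponding solutions $U^n$ exist on a common interval $[0,T]$ with $T=1/(C(1+\kappa))$, and they satisfy \eqref{E:BVbounds} uniformly. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly on $(0,T]\times\Sigma$ to a limit $U$. The bounds \eqref{E:BVbounds} pass to the limit, and so does the vanishing of the curl. By dominated convergence, $U$ satisfies the weak forms of \eqref{E:euler} and of the energy equality, with data $U_0$.

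\medskip\noindent\textbf{Step 4: Stability and uniqueness.}
We use the relative entropy method of Dafermos and DiPerna \cite{Da,Di}, which was applied to multi-dimensional rarefaction waves in \cite{CC}. For a function $F$ of the density, write $F(\tilde\rho|\rho):=F(\tilde\rho)-F(\rho)-F'(\rho)(\tilde\rho-\rho)$. Let $\mathfrak e$ be a primitive of $\mathfrak h$, and put
\[
\mathcal H:=\tfrac12\tilde\rho\,|\tilde v-v^n|^2+\mathfrak e(\tilde\rho|\rho^n).
\]
This quantity is comparable to $|\tilde U-U^n|^2$. Since $U^n$ is smooth and $\tilde U$ is an entropy solution, we have, in distributions and with the initial data,
\[
\p_t\mathcal H+\dive\mathcal Y\le-\tilde\rho\,(\tilde v-v^n)^i(\tilde v-v^n)^j\,\p_iv^n_j-p(\tilde\rho|\rho^n)\dive v^n,
\]
where the relative energy flux satisfies $|\mathcal Y|\le C'\mathcal H$. Since $0\le p(\tilde\rho|\rho^n)\le C'\mathcal H$, the second bound in \eqref{E:BVbounds} shows that the right-hand side is at most $C'(1+\kappa)\mathcal H$, after enlarging $C'$. We integrate over the region $\{|x|\le b+C'(t-t'),\ 0\le t'\le t\}$ and apply Gr\"onwall's inequality, recalling that $(1+\kappa)T\le1$. This gives \eqref{E:stab} with $U^n$ and $U^n_0$ in place of $U$ and $U_0$. Letting $n\to\infty$ completes the proof. \qed

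\begin{thebibliography}{99}
\bibitem{AS22} L. Abbrescia and J. Speck, \emph{The emergence of the singular boundary from the crease in 3D compressible Euler flow}, arXiv:2207.07107.
\bibitem{AS26} L. Abbrescia and J. Speck, \emph{The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow}, arXiv:2609.03101.
\bibitem{Al86} S. Alinhac, \emph{Paracomposition et op\'erateurs paradiff\'erentiels}, Comm. Partial Differential Equations 11 (1986), 87--121.
\bibitem{Al89} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989), 173--230.
\bibitem{Al99} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149 (1999), 97--127.
\bibitem{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 209--246.
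\bibitem{BSV} T. Buckmaster, S. Shkoller, and V. Vicol, \emph{Shock formation and vorticity creation for 3d Euler}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CC} G.-Q. Chen and J. Chen, \emph{Stability of rarefaction waves and vacuum states for the multidimensional Euler equations}, J. Hyperbolic Differ. Equ. 4 (2007), 105--122.
\bibitem{Ch07} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, European Mathematical Society, 2007.
\bibitem{Ch19} D. Christodoulou, \emph{The Shock Development Problem}, European Mathematical Society, 2019.
\bibitem{CM} D. Christodoulou and S. Miao, \emph{Compressible Flow and Euler's Equations}, International Press, 2014.
\bibitem{CJS} F. Colombini, E. Jannelli, and S. Spagnolo, \emph{Well-posedness in the Gevrey classes of the Cauchy problem for a non-strictly hyperbolic equation with coefficients depending on time}, Ann. Scuola Norm. Sup. Pisa 10 (1983), 291--312.
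\bibitem{CG} A. Corli and O. Gu\`es, \emph{Stratified solutions for systems of conservation laws}, Trans. Amer. Math. Soc. 353 (2001), 2459--2486.
\bibitem{Da} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979), 167--179.
\bibitem{Di} R. J. DiPerna, \emph{Uniqueness of solutions to hyperbolic conservation laws}, Indiana Univ. Math. J. 28 (1979), 137--188.
\bibitem{Gla} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963), 203--210.
\bibitem{Gl} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965), 697--715.
\bibitem{JL1} J. Jia and T. Luo, \emph{Multi-dimensional structural stability of mixed Riemann configurations containing centered rarefaction waves and surfaces of discontinuities of gas dynamics}, arXiv:2603.14696.
\bibitem{JL2} J. Jia and T. Luo, \emph{Multi-dimensional centered rarefaction waves of gas dynamics with vacuum states}, arXiv:2610.18177.
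\bibitem{Lax} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964), 611--613.
\bibitem{Luk} J. Luk, \emph{On the local existence for the characteristic initial value problem in general relativity}, Int. Math. Res. Not. (2012), 4625--4678.
\bibitem{LR1} J. Luk and I. Rodnianski, \emph{Local propagation of impulsive gravitational waves}, Comm. Pure Appl. Math. 68 (2015), 511--624.
\bibitem{LR2} J. Luk and I. Rodnianski, \emph{Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations}, Camb. J. Math. 5 (2017), 435--570.
\bibitem{LS} J. Luk and J. Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity}, Invent. Math. 214 (2018), 1--169.
\bibitem{LY1} T.-W. Luo and P. Yu, \emph{On the stability of multi-dimensional rarefaction waves I: the energy estimates}, arXiv:2302.09714.
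\bibitem{LY2} T.-W. Luo and P. Yu, \emph{On the stability of multi-dimensional rarefaction waves II: existence of solutions and applications to Riemann problem}, arXiv:2305.06308.
\bibitem{Ma} A. Majda, \emph{The existence of multi-dimensional shock fronts}, Mem. Amer. Math. Soc. 43 (1983), no. 281.
\bibitem{Me91} G. M\'etivier, \emph{Ondes soniques}, J. Math. Pures Appl. 70 (1991), 197--268.
\bibitem{Me08} G. M\'etivier, \emph{Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems}, Edizioni della Normale, 2008.
\bibitem{Mey} Y. Meyer, \emph{Remarques sur un th\'eor\`eme de J.-M. Bony}, Rend. Circ. Mat. Palermo (2), Suppl. 1 (1981), 1--20.
\bibitem{Ol57} O. A. Oleinik, \emph{Discontinuous solutions of non-linear differential equations}, Uspekhi Mat. Nauk 12 (1957), 3--73.
\bibitem{Ol70} O. A. Oleinik, \emph{On the Cauchy problem for weakly hyperbolic equations}, Comm. Pure Appl. Math. 23 (1970), 569--586.
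\bibitem{Ra} J. Rauch, \emph{BV estimates fail for most quasilinear hyperbolic systems in dimensions greater than one}, Comm. Math. Phys. 106 (1986), 481--484.
\bibitem{RR} J. Rauch and M. Reed, \emph{Striated solutions of semilinear, two-speed wave equations}, Indiana Univ. Math. J. 34 (1985), 337--353.
\bibitem{Re} A. D. Rendall, \emph{Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations}, Proc. Roy. Soc. London Ser. A 427 (1990), 221--239.
\bibitem{SV} S. Shkoller and V. Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. 237 (2024); arXiv:2310.08564.
\bibitem{ST} H. Smith and D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005), 291--366.
\bibitem{SY} J. Speck and S. Yu, \emph{The characteristic initial value problem for the 3D compressible Euler equations}, arXiv:2611.04201.
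\end{thebibliography}

\end{document}
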